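\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\sB}{\mathscr{B}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
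\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title{The refined Viehweg conjecture along the leaves of a foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kebekus and Kov\'acs bounded the variation of a smooth family of
canonically polarized varieties over a surface in terms of the
logarithmic Kodaira dimension of the base. Their bound is now known in
every dimension. We extend it from the tangent sheaf of the base to an
arbitrary foliation, with no assumption on the rank, the singularities
or the leaves. If the foliation has non-negative numerical dimension,
then this number bounds the variation along the leaves. Otherwise the
variation along the leaves is not maximal. The bound is sharp. It holds
whenever the fibers have good minimal models, and in this generality it
fails for the Kodaira dimension. As a consequence, over the base of a
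family of maximal variation, the determinant of every rank $r$ quotient
of the logarithmic cotangent sheaf has numerical dimension at least~$r$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

Consider a smooth projective family $f^\circ:X^\circ\to S^\circ$ of
canonically polarized varieties. When $S^\circ$ is a quasi-projective
surface, Kebekus and Kov\'acs \cite{KK07} showed that the moduli map
factors through the fibration produced by the log minimal model program
of $S^\circ$. This gives the refined form of Viehweg's conjecture:
\begin{equation}\label{eq:KK}
  \kappa(S^\circ)=-\infty \text{ and } \Var(f^\circ)<\dim S^\circ,
  \qquad\text{or}\qquad \Var(f^\circ)\le\kappa(S^\circ).
\end{equation}
They treated threefolds in \cite{KK10}. Building on
\cite{VZ02,CP15,CP19,PS17}, Taji \cite{Taj16,Taj23} proved
\eqref{eq:KK} in every dimension, for all families whose fibers have
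good minimal models.

These results compare the variation in all directions with the whole
canonical class. They can be applied to the leaves of a foliation if the
leaves are algebraic, but not if they are transcendental. In this paper
we prove the analogue of \eqref{eq:KK} for every foliation. Only the
canonical class of the foliation enters the bound.

\subsection{Main results}

Let $f^\circ:X^\circ\to S^\circ$ be a smooth projective morphism with
connected fibers over a quasi-projective manifold of any dimension.
Assume that the fibers have good minimal models; canonically polarized
fibers are the basic example. Fix a smooth projective compactification
$S$ whose boundary $D=S\setminus S^\circ$ is a simple normal crossing
divisor.

A \emph{distribution} is a saturated subsheaf $\sF\subset T_S(-\log D)$.
It is a \emph{foliation} if it is closed under the Lie bracket. We put
$K_\sF=-c_1(\sF)$. This is the usual canonical class plus those
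components of $D$ to which $\sF$ is not tangent. Let
\[
  \nu(\sF)\in\{-\infty,0,1,\dots,\dim S\}
\]
be the minimum of the numerical dimension $\nu(K_\sF)$ over all
birational models of $(S,D)$; see Section~\ref{ssec:conv}.

We say that \emph{the moduli map factors through} a rational fibration
$\phi:S\dashrightarrow B$ if $f^\circ$ is birationally isotrivial over a
very general fiber of $\phi$. The \emph{variation along $\sF$}, written
$\Var_\sF(f^\circ)$, is the minimum of the generic rank of $d\phi|_\sF$
over all such $\phi$. For canonically polarized fibers it is the generic
rank on $\sF$ of the differential of the moduli map. For
$\sF=T_S(-\log D)$ it is $\Var(f^\circ)$.

\begin{thm}\label{thm:main}
Let $\sF\ne0$ be any foliation on $(S,D)$.
\begin{enumerate}
\item If $\nu(\sF)=-\infty$, then $\Var_\sF(f^\circ)<\rank\sF$. Moreover,
  $\sF$ contains a non-zero foliation with algebraic leaves along which
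  the variation is zero.
\item If $\nu(\sF)\ge0$, then $\Var_\sF(f^\circ)\le\nu(\sF)$.
\end{enumerate}
\end{thm}

The factorization of the moduli map has the following counterpart.

\begin{thm}\label{thm:factor}
Let $\sF\neq0$ be any foliation on $(S,D)$.
\begin{enumerate}
\item Let $\lambda:S\dashrightarrow Z$ be a birational contraction such
  that $(Z,\lambda_*D)$ is projective, $\bQ$-factorial and log
  canonical. Let $g:Z\to T$ be a fibration with $\dim T<\dim Z$,
  $\rho(Z/T)=1$ and $-\lambda_*K_\sF$ relatively ample. Then the moduli
  map factors through $g\circ\lambda$.
\item Assume that $\nu(\sF)\ge0$. Let $g:S\to T$ be a fibration such
  that $K_\sF$ has numerical dimension zero on a very general fiber.
  Then the variation along $\sF\cap\ker dg$ is zero.
\end{enumerate}
\end{thm}

If $K_S+D$ is pseudo-effective, integrability is not needed.

\begin{cor}\label{cor:quot}
Assume that $K_S+D$ is pseudo-effective. Then every torsion-free
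quotient $\sQ\neq 0$ of $\Omega^1_S(\log D)$ satisfies
\[
  \nu(\det\sQ)\ \ge\ \Var_{\sQ^*}(f^\circ)\ \ge\
  \Var(f^\circ)-(\dim S-\rank\sQ).
\]
In particular, if $\Var(f^\circ)=\dim S$, then
$\nu(\det\sQ)\ge\rank\sQ$ for every such $\sQ$.
\end{cor}

For $\sQ=\Omega^1_S(\log D)$ the last assertion is Viehweg's conjecture.
For other quotients, Campana and P\u aun \cite[Thm.~1.3]{CP19} proved
that $\nu(\det\sQ)\ge0$.

The lower bounds come from the next inequality, which does not involve a
family.

\begin{thm}\label{thm:ineq}
Let $S$ be a projective manifold of dimension $n$, let $D$ be a reduced
simple normal crossing divisor, and let $\sF$ be a distribution. Assume
that $\sF$ is a foliation with $\nu(\sF)\ge0$, or that $K_S+D$ is
pseudo-effective. Let $\sB\subset\Omega^1_S(\log D)$ be a saturated
subsheaf of rank $b$, and let $k$ be the rank of $\sB\to\sF^*$. If
$\chi$ is a nef $\bQ$-divisor such that $c_1(\sB)-\chi$ is
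pseudo-effective, and $H$ is ample, then
\[
  \binom bk\,\langle K_\sF^k\rangle\cdot\chi^{b-k}\cdot H^{n-b}
  \ \ge\ \chi^b\cdot H^{n-b}.
\]
In particular, $\nu(K_\sF)\ge k$ if $\chi^b\cdot H^{n-b}>0$.
\end{thm}

\begin{rem}
The examples of Section~\ref{sec:examples} show that the bound in
Theorem~\ref{thm:main}(2) and the constant in Theorem~\ref{thm:ineq} are
optimal. They also show that Theorem~\ref{thm:main} fails if $\nu(\sF)$
is replaced by the Kodaira dimension, or by $\nu(K_\sF)$ on a single
model. The example for the Kodaira dimension is a family of abelian
varieties. We do not know one with canonically polarized fibers, and we
do not classify the cases of equality.
\end{rem}

\begin{rem}
For $\sF=T_S(-\log D)$, Theorem~\ref{thm:main} is \eqref{eq:KK} up to
log abundance, which is classical in dimension at most three and has
been announced in general \cite{OAI26}. We claim nothing new in that
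case: Taji's theorem is one of our inputs. Abundance is not used.
Theorem~\ref{thm:factor}(1) is close to \cite{KK10,Loh13}. The main new
statements are Theorems~\ref{thm:main}(2) and~\ref{thm:ineq}.

Among the earlier results on transcendental foliations, the closest
concern rank one and corank one. In rank one, the classification on
surfaces \cite{McQ08} and Brunella's theorem on the leafwise Poincar\'e
metric \cite{Bru03} can be combined with Brody hyperbolicity
\cite{VZ03}. Foliations of corank one with numerically trivial canonical
class are described in \cite{LPT18}.
\end{rem}

\subsection{Conventions and notation}\label{ssec:conv}

The ground field is $\mathbb C$. A \emph{smooth pair} is a projective
manifold with a reduced simple normal crossing divisor. A \emph{model}
of $(S,D)$ is a smooth pair $(W,D_W)$ with a birational morphism
$\pi:W\to S$ such that $D_W\supset\pi^{-1}(D)$. It is \emph{strict} if
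$D_W=\pi^{-1}(D)$. Saturated sheaves of logarithmic vector fields or
forms on $S$ induce saturated sheaves on $W$, which we denote by
$\sF_W$, $\sB_W$ and so on. A \emph{fibration} is a surjective morphism
of normal projective varieties with connected fibers.

We write $L_1\preceq L_2$ if $L_2-L_1$ is pseudo-effective, and we often
omit pull-backs from the notation. By the negativity lemma, a nef divisor
$\beta$ on a birational modification $\pi$ of a $\bQ$-factorial variety
satisfies $\beta\le\pi^*\pi_*\beta$.

We use the numerical dimension of \cite{BDPP13}. If $L$ is
pseudo-effective and $N_1,\dots,N_{n-k}$ are nef, then
\[
  \langle L^k\rangle\cdot N_1\cdots N_{n-k}
  =\inf_A\ \sup_\beta\ \beta^k\cdot N_1\cdots N_{n-k}.
\]
Here $A$ runs through the ample $\bQ$-divisors, and $\beta$ through the
nef $\bQ$-divisors on modifications of $S$ with $\beta\preceq L+A$. The
number $\nu(L)$ is the largest $k$ with
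$\langle L^k\rangle\cdot H^{n-k}>0$, for $H$ ample. If $L$ is not
pseudo-effective, then $\nu(L)=-\infty$. Thus
$\nu(\sF)=\min_W\nu(K_{\sF_W})$.

Enlarging the boundary can only increase $K_\sF$. On a strict model one
has $\pi_*K_{\sF_W}=K_\sF$, and hence $\nu(K_{\sF_W})\le\nu(K_\sF)$. So
the minimum is attained on all sufficiently high strict models.

\subsection{Outline of proof, outline of paper}

Campana's core map and Taji's theorem provide a sheaf $\sB$ as in
Theorem~\ref{thm:ineq}. The forms in $\sB$ that vanish on $\sF$ give a
line bundle of logarithmic $(b-k)$-forms whose class is at least
$\chi-K_\sF$. If $K_\sF$ is nef, Bogomolov--Sommese vanishing on complete
intersections then forces $K_\sF^k\ne0$.

In general we follow the idea of \cite{KK07}: pass to a minimal model,
and return by an extension theorem for differential forms. Since the
singularities of $\sF$ are arbitrary, we do not use the minimal model
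program for foliations, for which see \cite{CS26}. In
Section~\ref{sec:approx} we construct an approximate minimal model by an
ordinary log minimal model program. The point is to show that this
program contracts the base locus of $K_\sF$, up to a small error. This
follows from Theorem~\ref{thm:key}, whose proof is analytic.
Theorem~\ref{thm:ineq} is proved in Section~\ref{sec:BS}, and Part~2
contains the application to families.

\part{TECHNIQUES}

\section{Pseudo-effective divisors and distributions}

\subsection{Asymptotic multiplicities}

For a big $\bQ$-divisor $L$ and a prime divisor $\Gamma$, let
$\sigma_\Gamma(L)$ be the infimum of $\mult_\Gamma L'$ over all effective
$L'\sim_\bQ L$. For pseudo-effective $L$, put
$\sigma_\Gamma(L)=\lim_{t\downarrow0}\sigma_\Gamma(L+tA)$ with $A$ ample.
Let $N_\sigma(L)=\sum_\Gamma\sigma_\Gamma(L)\Gamma$, which is a finite
sum.

\begin{fact}[{\cite[Ch.~III]{Nak04}, \cite[Prop.~2.8]{ELMNP}}]\label{fact:sigma}
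The function $\sigma_\Gamma$ is numerical, homogeneous and subadditive.
It is continuous on the big cone and vanishes on nef classes.
\begin{enumerate}
\item If $\sigma_\Gamma(L)=0$ and $A$ is an ample $\bQ$-divisor, then
  $L+A$ is $\bQ$-linearly equivalent to an effective divisor whose
  support does not contain $\Gamma$.
\item Let $L$ be big and let $\pi:W\to S$ be a birational morphism of
  projective manifolds. Let $X\ge0$ be a divisor on $W$ with
  $\Supp\pi_*X\subset\Supp N_\sigma(L)$. Then
  $N_\sigma(\pi^*L+X)=N_\sigma(\pi^*L)+X$. \qed
\end{enumerate}
\end{fact}

\subsection{Totally pseudo-effective distributions}

\begin{defn}
A distribution $\sF$ is \emph{totally pseudo-effective} if $K_\sK$ is
pseudo-effective for every model $(W,D_W)$ and every saturated subsheaf
$\sK\subset\sF_W$.
\end{defn}

The next lemma is a logarithmic form of an argument in \cite{CP19}.

\begin{lem}\label{lem:CP}
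Let $\sF$ be a foliation on a smooth pair $(S,D)$. Suppose that $K_\sK$
is not pseudo-effective for some saturated $\sK\subset\sF$. Then there
are a strict model $(W,D_W)$ and a fibration $g:W\to T$ whose very
general fiber $F$ has the following properties: $\dim F>0$, $F$ is
tangent to $\sF$, and $K_F+D_W|_F$ is not pseudo-effective. Furthermore,
$\nu(\sF)=-\infty$.
\end{lem}

\begin{proof}
By \cite{BDPP13} there is a movable curve class $\gamma$ with
$K_\sK\cdot\gamma<0$. The maximal $\gamma$-destabilizing subsheaf
$\sR\subset\sF$ therefore has positive slope. Exterior powers of
semistable sheaves are semistable \cite[\S2]{CP19}, so the bracket
$\bigwedge^2\sR\to\sF/\sR$ vanishes. By \cite[Thm.~1.1]{CP19}, a
foliation of positive minimal slope has algebraic leaves.

Choose a strict model on which $\sR$ is given by a fibration $g:W\to T$
of manifolds. By flattening we may assume that every divisor whose image
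in $T$ has codimension at least two is exceptional over $S$. Let $D(g)$
be the ramification divisor of $g$ over the codimension one points
of~$T$. If $K_F+D_W|_F$ were pseudo-effective, then
$K_{W/T}+D_W^{\rm hor}-D(g)$ would be pseudo-effective by
\cite[Thm.~2.11]{CP15}; see also \cite[Rem.~3.3 and the proof of
Thm.~3.4]{CP19}. Its push-forward to $S$ is $K_\sR$. This contradicts
$K_\sR\cdot\gamma<0$.

Finally, the foliation $\sF_W$ contains $\ker dg$, so it is the inverse
image of a foliation on $T$. Hence $\sF_W|_F$ is an extension of a
trivial bundle by $T_F(-\log D_W|_F)$. Thus
$K_{\sF_W}|_F=K_F+D_W|_F$, and $K_{\sF_W}$ is not pseudo-effective.
\end{proof}

\begin{cor}\label{cor:total}
Under either hypothesis of Theorem~\ref{thm:ineq}, $\sF$ is totally
pseudo-effective.
\end{cor}

\begin{proof}
For a foliation with $\nu(\sF)\ge0$, apply Lemma~\ref{lem:CP} on each
model. If $K_S+D$ is pseudo-effective, then so is every $K_W+D_W$. By
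\cite[Thm.~1.3]{CP19}, all torsion-free quotients of
$\Omega^1_W(\log D_W)$ then have pseudo-effective determinant.
\end{proof}

\section{Base loci along the boundary}

The following theorem is the technical center of the paper. On surfaces,
it should be compared with McQuillan's description of the negative part
of $K_\sF$ in \cite{McQ08}.

\begin{thm}\label{thm:key}
Let $(W,D)$ be a smooth pair, $\Gamma$ a component of $D$, $\sF\ne0$ a
distribution and $M$ a nef $\bQ$-divisor. Assume that $K_W+D+M$ and
$K_\sF+M$ are pseudo-effective. Then
\[
  \sigma_\Gamma(K_W+D+M)=0\quad\Longrightarrow\quad
  \sigma_\Gamma(K_\sF+M)=0.
\]
\end{thm}

The statement is trivial on curves, so let $n=\dim W\ge2$.

\subsection{Two preliminary results}

We need Fujita approximations that are almost orthogonal to the relative
canonical divisor. Their existence was conjectured by Li \cite{Li21} and
proved by Trusiani \cite{Tru26}. For completeness we give a proof based
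on \cite{BCHM10}.

\begin{lem}\label{lem:fujita}
Let $\Lambda$ be a big $\bQ$-divisor on $W$ and let $\eta>0$. There are a
model $\pi:(Y,D_Y)\to(W,D)$ with $D_Y=\pi^{-1}(D)\cup\Exc(\pi)$ and a
decomposition $\pi^*\Lambda\sim_\bQ\alpha+E$, with $\alpha$ ample and $E$
effective, such that
\[
  \alpha^n\ge\tfrac12\vol(\Lambda),\qquad
  (E+K_{Y/W})\cdot\alpha^{n-1}\le\eta .
\]
\end{lem}

\begin{proof}
The function $g(t)=\vol(\Lambda+tK_W)^{1/n}$ is concave near $0$. Let
$g'$ be its right derivative at $0$. For small rational $t>0$, choose an
ample Fujita approximation $\alpha_0\preceq\Lambda$ on a smooth
modification $Y_0$ with $(\alpha_0^n)^{1/n}\ge g(0)-t^2$.

For a fixed ample $H$ on $W$, the number $H\cdot\alpha_0^{n-1}$ is
bounded. Siu's inequality \cite[Thm.~2.2.15]{Laz04} therefore gives
$-K_W\preceq C\alpha_0$, with $C$ independent of $t$. So
$\alpha_0+tK_{Y_0}\succeq(1-Ct)\alpha_0$ is big, and it has a minimal
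model by \cite{BCHM10}. On a common resolution $Y$ we obtain a nef
divisor $\beta\le\alpha_0+tK_Y$ with
\[
  \beta^n=\vol(\alpha_0+tK_Y)=(\alpha_0+tK_Y)\cdot\beta^{n-1}.
\]
The negativity lemma gives $\beta\preceq\Lambda+tK_W$. Hence
$v=(\beta^n)^{1/n}$ satisfies $v\le g(t)$, and $v\to g(0)$ as $t\to0$. By
the Khovanskii--Teissier inequality,
\[
  tK_Y\cdot\beta^{n-1}=v^n-\alpha_0\cdot\beta^{n-1}
  \le v^{n-1}\bigl(g(t)-g(0)+t^2\bigr).
\]
Thus $\limsup_{t\to0}K_Y\cdot\beta^{n-1}\le g(0)^{n-1}g'$.

After increasing $C$, the class $(1+Ct)\Lambda-\beta$ is big. The
orthogonality estimate \cite[Thm.~4.1]{BDPP13} then shows that
$\Lambda\cdot\beta^{n-1}\to g(0)^n$. For fixed small $w>0$, Fujita
approximation and the Khovanskii--Teissier inequality give
$(\Lambda+wK_W)\cdot\beta^{n-1}\ge g(w)v^{n-1}$. Letting first $t$ and
then $w$ tend to $0$, we find
$\liminf K_W\cdot\beta^{n-1}\ge g(0)^{n-1}g'$.

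Consequently $K_{Y/W}\cdot\beta^{n-1}\to0$ and
$(\Lambda-\beta)\cdot\beta^{n-1}\to0$. Further blow-ups do not change
these numbers, so we may assume that $(Y,D_Y)$ is a smooth pair. Take $t$
small, and let $\alpha$ be $\beta/(1+Ct)$ plus a sufficiently small ample
divisor.
\end{proof}

The constant in the next estimate does not depend on the manifold. This
is essential for us, because $Y$ varies with $\eta$.

\begin{fact}[{\cite[Thm.~A]{GL25}}]\label{fact:GL}
Let $(Y,\omega_0)$ be a compact K\"ahler manifold of dimension $n$ and
let $\mu$ be a probability measure. Assume that
$\int|v|^{n+1}d\mu\le A$ for all $\omega_0$-psh functions $v$ with
$\sup v=0$. Then the oscillation of every bounded $\omega_0$-psh solution
of $(\omega_0+dd^c\varphi)^n=(\int\omega_0^n)\,\mu$ is bounded in terms
of $n$ and $A$ only. \qed
\end{fact}

\subsection{Proof of Theorem~\ref{thm:key}}

We regard $\sF$ as a twisted polyvector field and estimate its length in
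a metric with prescribed Ricci curvature. The use of such metrics for
subsheaves of the tangent sheaf, and the regularization in Step~3, go
back to \cite{Eno88,Gue16}. The auxiliary Monge--Amp\`ere equation in
Step~5 follows an idea of \cite{CC21,GPS24}.

We write metrics on $\bQ$-line bundles as local weights $\phi$, with
curvature $dd^c\phi$ representing the first Chern class. For an effective
$\bQ$-divisor $G$, let $\phi_G=\log|s_G|^2$ be the weight with curvature
$[G]$.

\subsubsection*{Step 1: setup}
By the definition of $\sigma_\Gamma$, we may add a small ample divisor to
$M$. Then $M$ is ample and $\Lambda=K_\sF+M$ is big. By
Fact~\ref{fact:sigma}(1), for every large integer $m$ there is an
effective divisor
\[
  P\sim_\bQ K_W+(1-\tfrac1m)D+M,\qquad\Gamma\not\subset\Supp P.
\]
Fix $m$. It suffices to prove that $\sigma:=\sigma_\Gamma(\Lambda)\le2/m$.

Choose a smooth weight $\psi_M$ on $M$ with K\"ahler curvature
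$\omega_M$, and a smooth weight $\psi_\Lambda$ on $\Lambda$ with
curvature $\theta$. The expression
\[
  \mu=\exp\bigl(\phi_P-(1-\tfrac1m)\phi_D-\psi_M\bigr)
\]
is a measure on $W$ with density in $L^p$ for some $p>1$. We normalize it
to have mass one. Put $r=\rank\sF$. The inclusion of $\sF$ defines a
section
\[
  \xi\in H^0\bigl(W,\textstyle\bigwedge^rT_W(-\log D)\otimes\sO_W(K_\sF)\bigr)
\]
without zeros in codimension one. We give $K_\sF$ the weight
$\psi_\Lambda-\psi_M$.

Given $\eta>0$, take $Y$, $\alpha$ and $E$ from Lemma~\ref{lem:fujita}.
Put
\[
  R=K_Y+D_Y-\pi^*(K_W+D),\qquad F=E+R.
\]
Then $0\le R\le2K_{Y/W}$, so $F\cdot\alpha^{n-1}\le2\eta$. Logarithmic
forms pull back to logarithmic forms, and
$\bigwedge^rT_W(-\log D)\simeq\Omega_W^{n-r}(\log D)\otimes\sO_W(-K_W-D)$.
Hence $\xi_Y=s_R\,\xi$ is a holomorphic section of
$\bigwedge^rT_Y(-\log D_Y)\otimes\sO_Y(\pi^*K_\sF+R)$. On $Y$ we have
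\[
  \mu=\exp\bigl(\phi_Q-(1-\tfrac1m)\phi_{D_Y}-\psi_M\bigr),\qquad
  Q=\pi^*P+(1-\tfrac1m)R+\tfrac1mK_{Y/W}\ge0 .
\]
A second parameter $\tau>0$ will appear. It is always taken sufficiently
small in terms of $\eta$ and the data on $Y$. The letter $C$ denotes
positive constants that are \emph{independent of $\eta$, $Y$ and $\tau$}.

\subsubsection*{Step 2: a reference metric}
We claim that $\alpha$ has a smooth weight $\psi_\alpha$ with K\"ahler
curvature $\omega_0$ such that the function
$\rho=\psi_\alpha+\phi_E-\psi_\Lambda$ satisfies
\begin{equation}\label{eq:ref}
  \rho\le0,\qquad \sup v\le\sup(v+\rho)+1
  \quad\text{for all $\omega_0$-psh functions $v$.}
\end{equation}
Start with any positively curved weight, with curvature $\omega_0'$ and
associated function $\rho'$. The $\omega_0'$-psh functions $v$ with
$v+\rho'\le0$ have a common upper bound $a$, by compactness. Their upper
envelope $V$ is $\omega_0'$-psh and lies below the continuous function
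$\min(-\rho',a)$. Demailly regularization and Dini's lemma give a
K\"ahler potential $V'$ with $V-1\le V'\le-\rho'$. Adding $V'$ to the
weight proves the claim.

If $v$ is $\omega_0$-psh with $\sup v=0$, then $v+\rho$ descends to a
$\theta$-psh function on $W$. By \eqref{eq:ref} its supremum lies in
$[-1,0]$. Such functions are bounded in every $L^q(W)$. Therefore
\begin{equation}\label{eq:moment}
  \int|v|^{n+1}d\mu\le\int|v+\rho|^{n+1}d\mu\le C .
\end{equation}
The case $v=0$ gives $\int|\rho|\,d\mu\le C$.

\subsubsection*{Step 3: a Monge--Amp\`ere equation}
For $G\in\{Q,F\}$, choose a smooth weight $\psi_G$ and an integer $l>0$
such that $lG$ is integral. The smooth weights
\[
  \phi_{G,\tau}=\tfrac1l\log\bigl(e^{l\phi_G}+\tau e^{l\psi_G}\bigr)
\]
decrease to $\phi_G$. They satisfy
$dd^c\phi_{G,\tau}\ge-\gamma_\tau\omega_0$, for smooth functions
$\gamma_\tau\ge0$. For fixed $Y$, these functions are uniformly bounded
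and tend to $0$ locally uniformly outside $\Supp(Q+F)$.

Let $\mu_\tau$ be the probability measure proportional to
$\exp(\phi_{Q,\tau}-(1-\frac1m)\phi_{D_Y}-\psi_M)$. Its density converges
to that of $\mu$ in $L^p(Y)$ for some $p>1$. Hence, for small $\tau$, we
have $\mu\le2\mu_\tau$, and $\int|v|^{n+1}d\mu_\tau\le C$ for all $v$ as
in \eqref{eq:moment}. By Fact~\ref{fact:GL}, every bounded $\omega_0$-psh
function $v$ satisfies
\begin{equation}\label{eq:osc}
  (\omega_0+dd^cv)^n\le4^n(\alpha^n)\,\mu_\tau
  \quad\Longrightarrow\quad\sup v-\inf v\le C .
\end{equation}

Let $\mathcal Y$ be the orbifold with underlying space $Y$ and isotropy
of order $m$ along each component of $D_Y$. Then $\alpha$ is a K\"ahler
class on $\mathcal Y$, and $\mu_\tau$ is a smooth volume form on it. By
Yau's theorem for orbifolds \cite{Fau19}, there is an orbifold K\"ahler
form $\omega=\omega_0+dd^c\varphi$ with
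\[
  \omega^n=(\alpha^n)\,\mu_\tau,\qquad\sup\varphi=0 .
\]
By \eqref{eq:osc} we have $\varphi\ge-C$. Furthermore,
\[
  \Ric\omega=\omega_M-dd^c\phi_{Q,\tau}\le\omega_M+\gamma_\tau\omega_0 .
\]

\subsubsection*{Step 4: the Bochner inequality}
Logarithmic vector fields lift holomorphically to orbifold charts. So
$\xi_Y$ is a twisted holomorphic section of $\bigwedge^rT_{\mathcal Y}$.
Its length in local trivializations defines a weight
$\log|\xi_Y|^2_\omega$ on $\pi^*K_\sF+R$. Hence
\[
  u=\log|\xi_Y|_\omega^2+\psi_M-\psi_\alpha-\varphi-\phi_{F,\tau}
\]
is a continuous function $\mathcal Y\to[-\infty,\infty)$, smooth where it
is finite. On a dense open subset of $W$ it equals
\begin{equation}\label{eq:u}
  u=\log|\xi|^2_\omega-\rho-\varphi-(\phi_{F,\tau}-\phi_F),
\end{equation}
where $|\xi|_\omega$ is computed with the fixed weight on $K_\sF$.

Put $\Delta=\tr_\omega dd^c$. The eigenvalues of the mean curvature of
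$\bigwedge^rT_{\mathcal Y}$ are sums of $r$ eigenvalues of $\Ric\omega$.
They are therefore at most $\tr_\omega(\omega_M+\gamma_\tau\omega_0)$.
Where $u$ is finite, the Bochner inequality gives
\begin{equation}\label{eq:bochner}
  \Delta u\ge-n-e,\qquad
  e:=\tr_\omega\bigl(dd^c\phi_{F,\tau}+\gamma_\tau\omega_0\bigr)\ge0 .
\end{equation}

Since $\varphi$ is uniformly bounded, the Chern--Levine--Nirenberg
inequality applies. It shows that the measures
$\omega_0\wedge\omega^{n-1}$ give small mass to small neighborhoods of
$\Supp(Q+F)$, uniformly in $\tau$. So
$\int\gamma_\tau\,\omega_0\wedge\omega^{n-1}\to0$ as $\tau\to0$. For
small $\tau$ we obtain
\begin{equation}\label{eq:error}
  \int e\,d\mu_\tau=\frac n{\alpha^n}\Bigl(F\cdot\alpha^{n-1}
  +\int\gamma_\tau\,\omega_0\wedge\omega^{n-1}\Bigr)\le C\eta .
\end{equation}

\subsubsection*{Step 5: $u$ is bounded outside a small set}
Since $\alpha\preceq\Lambda\preceq CM$, all numbers
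$\alpha^j\cdot M^{n-j}$ are at most $C$. Hence
\[
  \int|\xi|^2_\omega\,\omega_M^n\le C\int\omega^r\wedge\omega_M^{n-r}\le C .
\]
By \eqref{eq:u} we have $u\le\log|\xi|_\omega^2-\rho+C$. The measure
$\mu$ is absolutely continuous, and $\int|\rho|\,d\mu\le C$. By
Chebyshev's inequality there is thus a number $T$, independent of $\eta$
and $\tau$, with $\mu\{u>T-1\}\le4^{-n-1}$. For small $\tau$ it follows
that $\mu_\tau\{u>T-1\}\le4^{-n}/2$.

We can therefore choose a smooth function $h$ on $\mathcal Y$ with
\[
  0<h\le4^n,\qquad h=4^n\text{ on }\{u\ge T\},\qquad\int h\,d\mu_\tau=1 .
\]
Solve $(\omega+dd^cw)^n=h\,\omega^n$ on $\mathcal Y$, with $\sup w=0$.
Applying \eqref{eq:osc} to $\varphi+w$ gives $w\ge-C$. On $\{u\ge T\}$,
the inequality of arithmetic and geometric means gives
$n+\Delta w\ge4n$. The set $U=\{u+w>T\}$ is contained in $\{u>T\}$, so
\eqref{eq:bochner} yields
\[
  \Delta(u+w)\ge2n-e\quad\text{on }U .
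\]
Let $\vartheta:\mathbb R\to[0,1]$ be smooth, non-decreasing and zero on
$(-\infty,T]$. Integration by parts shows that
$\int\vartheta(u+w)\,\Delta(u+w)\,d\mu_\tau\le0$. Let $\vartheta$
increase to the indicator function of $(T,\infty)$. By \eqref{eq:error}
we get $\mu_\tau(U)\le C\eta$.

Outside $U$ we have $u\le T-w\le C$. Let $U'$ be the union of $U$ and
$\{\phi_{F,\tau}-\phi_F>1\}$. For small $\tau$, formula \eqref{eq:u} now
gives
\begin{equation}\label{eq:good}
  \mu(U')\le C\eta,\qquad
  e^{-\rho}\le C\,|\xi|_\omega^{-2}\quad\text{almost everywhere outside }U'.
\end{equation}

\subsubsection*{Step 6: end of the proof}
Fix a small coordinate polydisc $B\subset W$ around a general point of
$\Gamma$, with $D\cap B=\{z_1=0\}$. We may assume that its closure avoids
$\Supp P$ and the zeros of $\xi$. Fix an orbifold K\"ahler form
$\omega_1\in c_1(M)$ on $W$, with isotropy of order $m$ along $D$. In the
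chart $z_1=\zeta^m$ one has
$z_1\partial_{z_1}=\frac1m\zeta\partial_\zeta$. Hence, almost everywhere
on $B$,
\[
  C^{-1}|z_1|^{2/m}\le|\xi|^2_{\omega_1}
  \le C\,|\xi|^2_\omega\,\frac{\omega_1^r\wedge\omega^{n-r}}{\omega^n}.
\]
Both $\omega_1$ and $\omega$ have bounded potentials on $Y$. Integration
gives
\begin{equation}\label{eq:inverse}
  \int_B|z_1|^{2/m}\,|\xi|_\omega^{-2}\,d\mu_\tau
  \le C\,\frac{M^r\cdot\alpha^{n-r}}{\alpha^n}\le C .
\end{equation}

On $W$ we have $\rho\le0$ and
$\theta+dd^c\rho\ge[\pi_*E]\ge\sigma[\Gamma]$. The maximum principle in
the variable $z_1$, on a slightly larger polydisc, gives
$\rho\le\sigma\log|z_1|^2+C$ on $B$. Together with \eqref{eq:good} and
\eqref{eq:inverse}, this shows that
\[
  \int_{B\setminus U'}|z_1|^{2/m-2\sigma}\,d\mu\le C .
\]
The integrand, the measure and the constant do not depend on $\eta$, while
$\mu(U')\to0$ as $\eta\to0$. So the integral over all of $B$ is finite.
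On $B$ the density of $\mu$ is comparable to $|z_1|^{2/m-2}$. It follows
that $\sigma<2/m$. \qed

\section{Approximate minimal models}\label{sec:approx}

\begin{thm}\label{thm:approx}
Let $\sF\ne0$ be a totally pseudo-effective distribution on a smooth pair
$(S,D)$, and let $A$ be an ample $\bQ$-divisor. Then there are a model
$(W,D_W)$, a birational contraction $\lambda:W\dashrightarrow Z$ and a
nef $\bQ$-divisor $\beta$ on $Z$ such that:
\begin{enumerate}
\item $(Z,\lambda_*D_W)$ is projective, $\bQ$-factorial and dlt;
\item $\beta\preceq K_\sF+2A$ on every common resolution of $S$ and $Z$;
\item $\lambda_*K_{\sF_W}\preceq\beta$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $\Lambda=K_\sF+A$ and $H=A/2$. Write $\Lambda\sim_\bQ H+J$ with $J$
effective. For rational $\delta\in(0,1)$ put
\[
  \Lambda_\delta=\Lambda-\delta H\sim_\bQ(1-\delta)\Lambda+\delta J
  \sim_\bQ(1-\delta)H+J .
\]
The support of $N_\sigma(\Lambda_\delta)$ shrinks as $\delta$ decreases.
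For all small $\delta$ it is therefore a fixed reduced divisor $N$.
Choose positive rational numbers $\varepsilon$, $s$ and $\delta$, in this
order, such that:
\begin{itemize}
\item $\varepsilon<1$ and
  $(\Lambda+\varepsilon H)/(1-\varepsilon)\preceq\Lambda+A$;
\item $\frac12\varepsilon sH+K_S+D$ and $\varepsilon sH-(K_S+D+N)$ are
  ample;
\item $\Supp N_\sigma(\Lambda_\delta)=N$, and $H-4\delta J$ and
  $A-2(s+1)\delta J$ are ample.
\end{itemize}

\smallskip\noindent\emph{The model $W$.}
Let $\sJ=\sJ(\|l\Lambda_\delta\|)$ be the asymptotic multiplier ideal.
For $l$ large and divisible,
$\sJ\otimes\sO_S(l(\Lambda-\frac\delta2H))$ is globally generated
\cite[Cor.~11.2.13]{Laz04}. The zero set of $\sJ$ lies in $\Supp J$. Let
$\pi:W\to S$ be a log resolution of $\sJ$ and $D$ that is an isomorphism
outside this zero set, and write $\sJ\sO_W=\sO_W(-lE_0)$.

By subadditivity of multiplier ideals, the base ideal of
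$|jl\Lambda_\delta|$ lies in $\sJ^j$ for every $j$
\cite[\S11.2]{Laz04}. Thus
\[
  E_0\le N_\sigma(\pi^*\Lambda_\delta)\le N_\sigma(\pi^*\Lambda)+\delta\pi^*J .
\]
Add a suitable small exceptional divisor to $E_0$. We obtain a divisor
$E$ with the same support such that $\alpha=\pi^*\Lambda-E$ is ample and
\begin{equation}\label{eq:E}
  E\le N_\sigma(\pi^*\Lambda)+2\delta\pi^*J .
\end{equation}
Note that $\Supp\pi_*E\subset N$. Since
$N_\sigma(\pi^*\Lambda)\le\pi^*J$, we also have
$\alpha\succeq H-2\delta J\succeq H/2$. Put
$D_W=\pi^{-1}(D)\cup\Supp E$.

\smallskip\noindent\emph{The contraction.}
We have $K_W+D_W\succeq K_S+D\succeq-\varepsilon s\alpha$. Hence
\[
  K_W+D_W+s\alpha\succeq(1-\varepsilon)s\alpha
\]
is big. By \cite{BCHM10} it has a minimal model
$\lambda:W\dashrightarrow Z$, which satisfies (1). The divisor
\[
  \beta=\frac{\lambda_*(K_W+D_W+s\alpha)}{(1-\varepsilon)s}
\]
is nef, and $\lambda_*\alpha\preceq\beta$. On a common resolution of $W$
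and $Z$ we have $(1-\varepsilon)s\beta\le K_W+D_W+s\alpha$. Push this
forward to $S$ and apply the negativity lemma. This gives
\[
  \beta\preceq\frac{K_S+D+N+s\Lambda}{(1-\varepsilon)s}
  \preceq\frac{\Lambda+\varepsilon H}{1-\varepsilon}\preceq K_\sF+2A,
\]
which is (2).

\smallskip\noindent\emph{The divisors that survive.}
Write $K_{\sF_W}=\pi^*K_\sF+X$, with $X$ supported on $\Supp E$. Let
$X=X^+-X^-$ be the decomposition into positive and negative parts. Apply
Fact~\ref{fact:sigma}(2) to $(s+1)\Lambda_{\delta'}$ and let
$\delta'\to0$. We get
\begin{equation}\label{eq:Xplus}
  N_\sigma\bigl((s+1)\pi^*\Lambda+X^+\bigr)=(s+1)N_\sigma(\pi^*\Lambda)+X^+ .
\end{equation}

Let $\Gamma$ be a component of $E$ that is not contracted by $\lambda$.
Then $\Gamma\subset D_W$ and $\sigma_\Gamma(K_W+D_W+s\alpha)=0$.
Theorem~\ref{thm:key}, with $M=s\alpha+\pi^*A$, shows that
$\sigma_\Gamma$ vanishes on
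\[
  K_{\sF_W}+M=(s+1)\pi^*\Lambda+X^+-(sE+X^-).
\]
By subadditivity and \eqref{eq:Xplus},
\[
  (s+1)\,\sigma_\Gamma(\pi^*\Lambda)+\mult_\Gamma X^+\le\mult_\Gamma(sE+X^-).
\]
Rearranging and using \eqref{eq:E}, we find
\[
  \mult_\Gamma(E+X)\le(s+1)\bigl(\mult_\Gamma E-\sigma_\Gamma(\pi^*\Lambda)\bigr)
  \le2(s+1)\delta\,\mult_\Gamma\pi^*J .
\]
Therefore
$\lambda_*(E+X)\le2(s+1)\delta\,\lambda_*\pi^*J\preceq\lambda_*\pi^*A$.
Since $K_{\sF_W}=\alpha+E+X-\pi^*A$, we conclude that
$\lambda_*K_{\sF_W}\preceq\lambda_*\alpha\preceq\beta$.
\end{proof}

\section{A twisted Bogomolov--Sommese inequality}\label{sec:BS}

\subsection{Pulling back sheaves of forms}

The following is a standard consequence of the extension theorem
\cite[Thm.~1.5]{GKKP11}. That theorem says that reflexive logarithmic
forms on a log canonical pair have at most logarithmic poles along the
exceptional divisors of a log resolution.

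\begin{lem}\label{lem:ext}
Let $(Z,D_Z)$ be $\bQ$-factorial and log canonical, with $D_Z$ reduced.
Let $q:Y\to Z$ be a log resolution and
$D_Y=q_*^{-1}D_Z+\Exc(q)$. If $\sO_Y(G)\subset\Omega^p_Y(\log D_Y)$ is
saturated, then $G\ge q^*q_*G$.
\end{lem}

\begin{proof}
We may take $G$ to be the divisor of a rational $p$-form $u$, regarded as
a logarithmic form. Locally on $Z$, write $l\,q_*G=\operatorname{div}(h)$.
The normalization $Z'$ of $Z$ in $\mathbb C(Z)(h^{1/l})$ is \'etale over
$Z$ in codimension one. So $Z'$, with the preimage of $D_Z$, is log
canonical \cite[Prop.~5.20]{KM98}. The form $h^{-1/l}u$ is a reflexive
logarithmic form on $Z'$. By the extension theorem it has at most a
logarithmic pole along every divisor over $Z'$.

Let $\Gamma\subset Y$ be exceptional. Over the generic point of $\Gamma$,
the cover preserves the sheaf of logarithmic forms. Hence
$\mult_\Gamma G-\frac1l\operatorname{ord}_\Gamma h\ge0$.
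\end{proof}

\subsection{The inequality for nef twists}

The conclusion of the next lemma resembles the reverse
Khovanskii--Teissier inequality; compare \cite{JL23}.

\begin{lem}\label{lem:BS}
Let $(Y,D)$ be a smooth pair of dimension $n$, let
$\sO_Y(G)\subset\Omega^p_Y(\log D)$, and let $0\le p<b\le n$. If $\chi$,
$\beta$ and $H$ are nef $\bQ$-divisors with $\chi\preceq G+\beta$, then
\[
  \chi^b\cdot H^{n-b}\le\binom bp\,\chi^p\cdot\beta^{b-p}\cdot H^{n-b}.
\]
\end{lem}

\begin{proof}
By continuity we may assume that $\chi$, $\beta$ and $H$ are ample, and
that $G+\beta-\chi$ is $\bQ$-linearly equivalent to an effective divisor.
A non-zero $p$-form stays non-zero on a general complete intersection of
very ample divisors of dimension greater than $p$. So the hypotheses pass
to such complete intersections. Cutting by multiples of $H$, we reduce to
the case $n=b$.

Put $k=b-p$. Choose $l$ such that $l\chi$ and $l\beta$ are very ample.
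Let $V$ be the intersection of $k$ general members of $|l\beta|$, so that
$\dim V=p$. Consider the intersections $Y'$ of $k-1$ general members of
the linear system that they span; if $k=1$, then $Y'=Y$. These $Y'$ sweep
out a dense subset of $Y$. Each is a general complete intersection of
dimension $p+1$ and contains $V$ as a divisor of class $l\beta$.

By Bogomolov--Sommese vanishing \cite[Cor.~6.9]{EV92}, $G|_{Y'}$ is not
big. Hence $(\chi-\beta)|_{Y'}$ is not big. It follows that no non-zero
section of $\sO_Y(jl\chi)$ vanishes to order $j+1$ along $V$. The
conormal bundle of $V$ is $\sO_V(-l\beta)^{\oplus k}$, so
\[
  h^0(Y,jl\chi)\le\sum_{i=0}^j\binom{i+k-1}{k-1}h^0(V,jl\chi-il\beta)
  \le\binom{j+k}k\,h^0(V,jl\chi).
\]
Comparing the coefficients of $j^b$ gives
$\chi^b/b!\le\chi^p\cdot\beta^k/(k!\,p!)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ineq}}

By Corollary~\ref{cor:total}, $\sF$ is totally pseudo-effective. We may
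assume that $k\ge1$. Put $p=b-k$. Given an ample $\bQ$-divisor $A$, take
$W$, $Z$ and $\beta$ from Theorem~\ref{thm:approx}.

The line bundle $\det\sB\subset\Omega^b_S(\log D)$ pulls back into
$\Omega^b_W(\log D_W)$. Hence $\chi\preceq c_1(\sB_W)$. Let
$\sG=\ker(\sB_W\to\sF_W^*)$, and let $\sK\subset\sF_W$ be the annihilator
of $\sB_W$. Both sheaves are saturated, and $\sG$ has rank $p$. The
inclusion $\sB_W/\sG\subset(\sF_W/\sK)^*$ is generically an isomorphism.
Therefore
\[
  c_1(\sB_W)-c_1(\sG)\preceq K_{\sF_W}-K_\sK\preceq K_{\sF_W}.
\]
Pushing forward to $Z$ gives
$\lambda_*\chi\preceq\lambda_*c_1(\sG)+\beta$.

Let $q:Y\to Z$ be a log resolution of $(Z,\lambda_*D_W)$ that dominates
$W$, with boundary $D_Y$ as in Lemma~\ref{lem:ext}. Let
$\sO_Y(G)\subset\Omega_Y^p(\log D_Y)$ be the saturated line bundle
induced by $\det\sG$. Then $q_*G=\lambda_*c_1(\sG)$. The negativity lemma
and Lemma~\ref{lem:ext} give
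\[
  \chi\preceq q^*q_*\chi\preceq q^*q_*G+\beta\preceq G+\beta .
\]
By Lemma~\ref{lem:BS},
$\chi^b\cdot H^{n-b}\le\binom bk\,\beta^k\cdot\chi^{b-k}\cdot H^{n-b}$.
Since $\beta\preceq K_\sF+2A$ and $A$ is arbitrary, the theorem follows.
\qed

\part{PROOF OF THEOREMS~\ref*{thm:main} AND~\ref*{thm:factor}}

\section{Setup and notation}

We return to the family $f^\circ$. Recall that a smooth pair is
\emph{special} if $\kappa(\mathscr L)<p$ for every $p>0$ and every line
bundle $\mathscr L$ of logarithmic $p$-forms. We use two results.

\begin{fact}[The core, \cite{Cam11}]\label{fact:core}
There are a strict model $(S',D')$ and a fibration $c:S'\to C$ onto a
manifold with the following properties. A very general fiber, with its
induced boundary, is special. The saturation
$\sB\subset\Omega^1_{S'}(\log D')$ of $c^*\Omega^1_C$ satisfies
$\kappa(\det\sB)=\dim C$. \qed
\end{fact}

\begin{fact}[{\cite[Thm.~1.1]{Taj23}}]\label{fact:taji}
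A smooth projective family of varieties with good minimal models over a
special quasi-projective manifold is birationally isotrivial. \qed
\end{fact}

The family pulls back to $S'\setminus D'$. By Fact~\ref{fact:taji}, the
moduli map factors through $c$. So every distribution $\sF$ satisfies
\begin{equation}\label{eq:var}
  \Var_\sF(f^\circ)\le\rank(dc|_\sF).
\end{equation}

The bundle $\det\sB$ is trivial on a general fiber of $c$. Its Iitaka map
therefore factors through a generically finite rational map on $C$. After
blowing up $C$ and $S'$, we find an ample $\bQ$-divisor on $C$ whose
pull-back $\chi$ satisfies
\begin{equation}\label{eq:chi}
  \chi\preceq c_1(\sB).
\end{equation}
This inequality persists on every model of $(S',D')$. It also passes to
fibers.

\begin{lem}\label{lem:fiber}
Let $F$ be a very general fiber of a fibration on a model of $(S',D')$,
with induced boundary $D_F$. Let $\sB_F\subset\Omega_F^1(\log D_F)$ be
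the saturation of the image of $\sB|_F$. Then $\rank\sB_F=\dim c(F)$ and
$\chi|_F\preceq c_1(\sB_F)$.
\end{lem}

\begin{proof}
The first assertion is generic smoothness. The kernel of
$\sB|_F\to\sB_F$ lies in the conormal bundle of $F$, which is trivial.
So its determinant is anti-effective, and
$\chi|_F\preceq c_1(\sB)|_F\preceq c_1(\sB_F)$.
\end{proof}

\section{Proof in case \texorpdfstring{$\nu(\sF)=-\infty$}{of numerical dimension minus infinity}}

\subsection{Proof of Theorem~\ref{thm:main}(1)}

After a further blow-up, $K_{\sF_{S'}}$ is not pseudo-effective. Let
$g:W\to T$ be the fibration given by Lemma~\ref{lem:CP}, and let $F$ be a
very general fiber. If $c|_F$ were generically finite, then
Lemma~\ref{lem:fiber} would give $\chi|_F\preceq K_F+D_F$. This is
impossible, since $K_F+D_F$ is not pseudo-effective.

Hence $\ker dg\cap\ker dc$ is a non-zero subfoliation of $\sF$ with
algebraic leaves. Both assertions now follow from \eqref{eq:var}. \qed

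\subsection{Proof of Theorem~\ref{thm:factor}(1)}

Let $q:Y\to Z$ be a log resolution of $(Z,\lambda_*D)$ that dominates
$S'$, with boundary $D_Y$ as in Lemma~\ref{lem:ext}. Then $(Y,D_Y)$ is a
model of $(S',D')$. It suffices to show that $c$ is constant on a general
fiber of $Y\to T$.

Suppose that it is not. Then $q_*\chi$ is represented by an effective
divisor that dominates $T$. Since $\rho(Z/T)=1$, it is $g$-ample. Let
$\sB'\subset\Omega_Y^1(\log D_Y)$ be the saturation of the sum of $\sB_Y$
and the image of $\Omega^1_T$. A twist of $\Omega^1_T$ is globally
generated, so $\chi\preceq c_1(\sB')+A_T$ for every sufficiently ample
divisor $A_T$ on $T$. Lemma~\ref{lem:ext} gives
$q^*q_*\chi\preceq c_1(\sB')+A_T$. After enlarging $A_T$, the class
$c_1(\sB')+A_T$ is therefore big.

This class is trivial on the general fibers of the map $Y\to C\times T$.
So that map is generically finite onto its image, and
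$\sB'=\Omega^1_Y(\log D_Y)$. Add the pull-back of a general member of
$|A_T|$ to the boundary. The resulting smooth pair has big log canonical
class. By Corollary~\ref{cor:total}, $K_{\sF_Y}+A_T$ is pseudo-effective.
Then so is $\lambda_*K_\sF+g^*A_T$. But this divisor is negative on the
fibers of $g$, a contradiction. \qed

\section{Proof in case \texorpdfstring{$\nu(\sF)\ge0$}{of non-negative numerical dimension}}

\subsection{Proof of Theorem~\ref{thm:main}(2) and Corollary~\ref{cor:quot}}

After a further blow-up we have $\nu(\sF)=\nu(K_{\sF_{S'}})$. Put
$b=\dim C$. Then $\chi^b\cdot H^{n-b}>0$ for ample $H$ on $S'$. By
\eqref{eq:chi}, Theorem~\ref{thm:ineq} applies to $\sB$. Together with
\eqref{eq:var} it gives
\[
  \Var_\sF(f^\circ)\le\rank(dc|_\sF)\le\nu(K_{\sF_{S'}})=\nu(\sF).
\]
This proves Theorem~\ref{thm:main}(2).

If $K_S+D$ is pseudo-effective, the same argument applies to the
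distribution $\sF=\sQ^*$, for which $K_\sF=c_1(\sQ)$. This is the first
inequality of Corollary~\ref{cor:quot}. The second holds because
restriction to a subspace lowers the rank of a linear map by at most the
codimension. If the variation is maximal, then $K_S+D$ is
pseudo-effective by Theorem~\ref{thm:main}(1). \qed

\subsection{Proof of Theorem~\ref{thm:factor}(2)}

The hypothesis is preserved on strict models, so we may assume that
$S=S'$. Put $\sG=\sF\cap\ker dg$, and assume that $\sG\ne0$. Let $F$ be
the geometric generic fiber of $g$. Its ground field is isomorphic to
$\mathbb C$, and $F$ with the restrictions of all our data is isomorphic
as a scheme to a very general fiber. Let $\sG_F$ be the induced foliation
on $(F,D_F)$.

Every strict model of $F$ is dominated by one that comes from a strict
model of $S$. Indeed, the given model is the blow-up of an ideal, and the
product of the Galois conjugates of that ideal descends. By
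Corollary~\ref{cor:total}, $K_\sG$ is pseudo-effective on every model of
$S$. Hence $\nu(\sG_F)\ge0$.

The sheaf $(\sF/\sG)|_F$ lies in the trivial normal bundle of $F$. So
$K_{\sG_F}\preceq K_\sF|_F$, and $\nu(K_{\sG_F})=0$. By
Lemma~\ref{lem:fiber}, Theorem~\ref{thm:ineq} applies to $\sG_F$ and
$\sB_F$. It shows that $dc$ vanishes on $\sG_F$, and hence on $\sG$. The
assertion follows from \eqref{eq:var}. \qed

\section{Sharpness}\label{sec:examples}

Let $B$ be the base of a Kodaira fibration, that is, a projective curve
carrying a non-isotrivial smooth family of curves of genus at least two.

\begin{example}
Let $0\le k\le r\le n$ with $r\geq 1$. Put $S=B^k\times A$, where $A$ is
an abelian variety of dimension $n-k$, and take the product of the $k$
families pulled back from the factors $B$. Let $\sF$ be the sum of
$T_{B^k}$ and a linear foliation of rank $r-k$ on $A$. Then
$\Var_\sF(f^\circ)=\nu(\sF)=k$. So Theorem~\ref{thm:main}(2) is sharp for
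canonically polarized families, in every dimension and rank.
\end{example}

\begin{example}
Take a totally indefinite division quaternion algebra over a totally real
field of degree $n\ge2$. A small congruence subgroup gives a compact
irreducible quotient $S$ of the $n$-dimensional polydisc. It carries a
family of polarized abelian varieties with finite moduli map. We have
$\Omega^1_S=L_1\oplus\dots\oplus L_n$, with $L_i$ nef and $L_i^2\equiv0$.

Let $\sF$ be the foliation tangent to the first $r$ factors, where
$0<r<n$. Then $K_\sF=L_1+\dots+L_r$, and
$\Var_\sF(f^\circ)=\nu(\sF)=r$. Moreover,
\[
  \binom nr\,K_\sF^r\cdot K_S^{n-r}=n!\,L_1\cdots L_n=K_S^n .
\]
So equality holds in Theorem~\ref{thm:ineq}, with $\sB=\Omega^1_S$ and
$\chi=K_S$.

On the other hand, $\kappa(K_\sF)=-\infty$. Indeed, $K_\sF$ is Hermitian
flat along the leaves of the complementary foliation, and these leaves
are dense. By the maximum principle, a section of $mK_\sF$ has constant
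length. It must vanish, because $K_\sF\not\equiv0$. Since the variation
along $\sF$ is maximal, Theorem~\ref{thm:main} fails for the Kodaira
dimension.
\end{example}

\begin{example}
Let $Q$ be a sufficiently ample divisor on $B$, and let $h$ be the class
of $\sO_{\bP^1}(1)$ on $B\times\bP^1$. A general section of
$T_{B\times\bP^1}\otimes\sO(h+Q)$ has isolated zeros. It defines a
foliation $\sF'$ with $K_{\sF'}=h+Q$ that is not tangent to the fibers
over $B$.

Let $S=\bP(\sO_B^{\oplus2}\oplus\sO_B(-Q))$. The linear projection
$S\dashrightarrow B\times\bP^1$ is defined and smooth outside a curve,
and its relative canonical class is $-h-Q$. The inverse image $\sF$ of
$\sF'$ therefore has $K_\sF\sim0$. For the family pulled back from $B$ we
have $\Var_\sF(f^\circ)=1>\nu(K_\sF)$. So the minimum over models in the
definition of $\nu(\sF)$ cannot be omitted. Here $\nu(\sF)=-\infty$.
\end{example}

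\end{document}
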